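\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\qed}{\hfill $\square$\vskip .2cm}
\newcommand{\dist}{{\rm dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Growth of random trees under local attachment rules:
laws of large numbers and a criterion for power laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Growing random trees are considered in which the attachment weight of a
vertex depends on its evolving neighborhood, and not only on its degree.
The continuous-time version of such a tree is not a branching process. Its
mean semigroup is shown nevertheless to have a spectral gap. For every
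local rule whose weights are bounded below, are at most linear in the
degree, and stabilize at a polynomial rate around vertices of large degree,
the tree converges locally almost surely. The limiting degree distribution
is a power law if and only if a certain reproduction number exceeds one.
In that case the exponent is identified, the maximal degree has an almost
sure scaling limit, and one vertex eventually holds it. The law of large
numbers is also proved, in the absence of condensation, for preferential
attachment combined with an arbitrary bounded exploration of the tree.
\end{abstract}

\noindent{\sl AMS subject classifications}: Primary 05C80; secondary 60J85, 60K35.

\section{Introduction and results}

The explanation of power laws by reinforcement is due to Yule \cite{Yule}
and Simon \cite{Simon}, and was brought to networks by Barab\'asi and
Albert \cite{BA}. When the weight of a vertex is a function of its own
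degree, the resulting trees are well understood. The linear case was
treated in \cite{BRST}, \cite{Mori}. Athreya, Ghosh and Sethuraman
\cite{AGS} obtained degree growth rates, persistence of the maximal vertex
and a law of large numbers, for linear weights with random edge additions,
from an embedding in independent branching processes. Rudas, T\'oth and
Valk\'o \cite{RTV} treated nonlinear weights through Nerman's theorem
\cite{Nerman}. For persistence under nonlinear weights see \cite{DM},
\cite{BB}.

These embeddings require different vertices to acquire neighbors
independently in continuous time. Independence is lost as soon as a
newcomer looks at the neighbors of a candidate. Yet local mechanisms of
this kind are the ones usually offered as the origin of preferential
attachment (cf.\ \cite{Vazquez}, \cite{SK}, \cite{KR}). Their rate
equations generally do not close, since the frequency of a pattern depends
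on the frequencies of larger patterns. It is therefore natural to ask
whether a local rule has a limiting degree distribution at all, and which
local rules produce power laws.

The closest rigorous results concern particular structures. In \cite{FI}
the weight of a vertex depends on marks of its neighbors which are fixed
at birth. In \cite{BBH} the newcomer explores only in the direction of the
root. For undirected exploration, the ``random friend'' tree is studied in
\cite{CJ}, \cite{ABDDKL}, \cite{BDW}; almost all of its vertices are
leaves. Hartle and Krapivsky \cite{HK} analyze by rate equations a weight
which counts the neighboring leaves, and conjecture its degree exponent.

In this article both questions are answered for a general class of rules,
of arbitrary range and with no assumption that the interaction is weak or
monotone. The main idea is that an old vertex has a large degree, and so
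transmits little influence from one of its branches to another. This
serves as a substitute for the branching property. The tools have
precedents. The passage to continuous time goes back to \cite{AK}.
Correlation decay and changes of measure for jump processes on fixed
sparse graphs appear in \cite{GR1}, \cite{GR2}. The use of two norms to
obtain a spectral gap is classical (cf.\ \cite{Hennion}), and a
Perron--Frobenius theorem for a tree-valued process which does branch is
given in \cite{GSZ}.

\subsection{Model}
Trees are finite and have at least two vertices, and $d(v)$ denotes the
degree of $v$. An {\it attachment rule} is a positive function $w(T,v)$ of
a tree $T$ and a vertex $v\in T$, invariant under isomorphisms. Let $G_0$
be the edge $v_1v_2$. Given $G_n$, form $G_{n+1}$ by joining a new vertex
$v_{n+3}$ to one vertex $v\in G_n$, chosen with probability
\begin{equation}\label{model}
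\frac{w(G_n,v)}{\sum_{x\in G_n}w(G_n,x)}.
\end{equation}

For adjacent $u,z\in T$, the {\it branch} $T(u,z)$ is the component of $u$
after the edge $uz$ is deleted. We regard it as a {\it planted} tree: it is
rooted at $u$, and the deleted edge still counts in the degree of $u$. The
planted tree with a single vertex is written $\bullet$. The branches
{\it at} $v$ are the $T(u,v)$ with $u$ adjacent to $v$. Two trees $T,T'$
{\it agree at} $(u,z)$ if both contain this edge and $T(u,z)=T'(u,z)$.
Below, $a,b,L>0$, $q\in(0,1)$ and $\eps\in(0,1/2]$ are constants.

\begin{defn}\rm A rule is {\it local} if
\begin{equation}\label{bounds}
a\ \le\ w(T,v)\ \le\ b\,d(v),
\end{equation}
and if, whenever $T,T'$ agree at $(u,z)$ and $k\ge0$,
\begin{equation}\label{local}
\sum_{y\in T(u,z):\ \dist(y,u)\ge k}|w(T,y)-w(T',y)|\ \le\ Lq^k.
\end{equation}
\end{defn}

\begin{defn}\rm A local rule is {\it regular} if there are functions
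$g(S)$ and $w_\infty(S,y)$, of a planted tree $S$ and a vertex $y\in S$,
with the following property. Whenever $v\in T$ has degree $d$ and branches
$S_1,\dots,S_d$,
\begin{gather}
\Big|w(T,v)-\sum_{i=1}^d g(S_i)\Big|\ \le\ Ld^{1-\eps},\label{reg1}\\
\sum_{y\in S_i}|w(T,y)-w_\infty(S_i,y)|\ \le\ Ld^{-\eps}
\qquad(1\le i\le d).\label{reg2}
\end{gather}
\end{defn}

Thus a vertex of large degree collects a contribution from each of its
branches, and looks to each branch like a vertex of infinite degree. Since
$L$ is arbitrary, nothing is required around vertices of bounded degree
beyond locality. Letting $d\to\infty$ shows that $0\le g\le b$ and that
$w_\infty$ satisfies (\ref{bounds}). In our second class of rules, no
limit at large degrees is assumed.

\begin{defn}\rm A local rule is {\it preferential} if
$w(T,v)\ge a\,d(v)$ and, whenever $T,T'$ agree at $(u,z)$ and
$y\in T(u,z)$,
\begin{equation}\label{pref}
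|w(T,y)-w(T',y)|\ \le\ L\,d(y)\,d(u)^{-\eps}.
\end{equation}
\end{defn}

To describe the exponents, let $\{T_t\}_{t\ge0}$ be the Markov chain,
started from a tree $T$, in which each vertex $x$ receives a new leaf (a
``child'') at rate $w(T_t,x)$. Write $d_t(x)$ for the degree in $T_t$. For
$v\in T$, let $D_t(v)$ consist of $v$ and its descendants born in $(0,t]$.
With $\|\cdot\|_p$ denoting the $L^p$ norm, put
\[
\lambda=\lim_{t\to\infty}\frac1t\log\sup_{T,v}
\frac{E\sum_{x\in D_t(v)}d_t(x)}{d(v)},\qquad
\lambda_0=\lim_{t\to\infty}\frac1t\log\sup_{T,v}\frac{\|d_t(v)\|_2}{d(v)}.
\]
The limits exist by submultiplicativity, and $a\le\lambda\le2b$. The rule
is called {\it non-condensing} if $\lambda_0<\lambda$, that is, if a single
degree grows more slowly than the tree. This plays the role of the
Malthusian condition in \cite{RTV}. We will show that it holds for every
regular rule.

For a regular rule, let $\{S_t\}_{t\ge0}$ be the planted tree grown with
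rates $w_\infty$, and write $E_S$ for expectation when $S_0=S$. Define the
{\it reproduction number}
\[
m=\int_0^\infty E_\bullet[g(S_t)]\,dt\ \in[0,\infty].
\]
It is the mean number of new neighbors that one new neighbor eventually
earns for a vertex of infinite degree. When $m>1$, define $\kappa>0$ and
$\theta$ by
\begin{equation}\label{kappa}
\int_0^\infty e^{-\kappa t}E_\bullet[g(S_t)]\,dt=1,\qquad
\theta=\kappa/\lambda.
\end{equation}

The following examples are verified in subsection 3.4.

(a) {\it Degree--degree kernels.} Let
$w(T,v)=\beta+\sum_{u\sim v}K(d(v),d(u))$, where $\beta\ge0$, $K\ge0$ is
bounded, and $\beta+\inf K>0$. Suppose $K(j,k)$ converges at a polynomial
rate as either variable tends to infinity, uniformly in the other. This
rule is regular. It includes linear weights ($K\equiv1$), the leaf rule of
\cite{HK} ($K(j,k)=I(k=1)$), and the undirected redirection of \cite{KR}
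with redirection probability $r<1$ ($\beta=1-r$, $K(j,k)=r/k$).

(b) {\it Explorations.} Starting at a vertex $x$, an algorithm makes a
bounded number of steps. In each it selects a vertex already visited and
visits a uniformly random neighbor of it. At the end it outputs a visited
vertex, or nothing. Its decisions are arbitrary, possibly randomized,
functions of the history, including the degrees of the visited vertices.
For any function $s$ with $0\le s(j)\le Lj$, the rule
$w(T,v)=a\,d(v)+\sum_xs(d(x))P_x(\mbox{output }v)$ is preferential. It is
non-condensing at least when $a$ is large enough.

(c) {\it Random walks and PageRank.} Let $X$ be simple random walk on $T$,
and let $N$ be an independent number of steps with an exponential tail.
For every $a>0$, the rule $w(T,v)=a\,d(v)+\sum_xP_x(X_N=v)$ is preferential
and non-condensing. For geometric $N$ the last sum is the PageRank of $v$
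in the undirected tree.

\subsection{Results}
Let $d_i(n)$ be the degree of $v_i$ in $G_n$, let $M_n=\max_id_i(n)$, and
let $R_j(n)$ be the number of vertices of degree $j$ in $G_n$. We begin
with individual degrees.

\begin{thm}\label{Max}
Let the rule be regular. If $m\le1$, then $M_n=n^{o(1)}$ a.s. If $m>1$,
then $0<\theta<1$ and the following hold.

(i) For each $i$, $d_i(n)/n^\theta$ converges a.s.\ to a finite limit
$\gamma_i$ with $P(\gamma_i>0)>0$. If also $w(T,v)\ge a\,d(v)$ for all
$T,v$, then $\gamma_i>0$ a.s.

(ii) $M_n/n^\theta\to\max_i\gamma_i\in(0,\infty)$ a.s.

(iii) Almost surely, some vertex is the unique vertex of maximal degree in
$G_n$ for all large $n$.
\end{thm}

The second result is a strong law for all local statistics. For a finite
rooted tree $F$, let $R_{r,F}(n)$ count the vertices of $G_n$ whose ball of
radius $r$ is isomorphic to $F$.

\begin{thm}\label{LLN}
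Let the rule be regular, or let it be preferential and non-condensing.
There are $\eta>0$ and, for each $r\ge1$, a deterministic probability
distribution $\pi^{(r)}$ on finite rooted trees such that, for all $F$,
\[
\frac{R_{r,F}(n)}{n}=\pi^{(r)}(F)+O(n^{-\eta})\quad\mbox{a.s.}
\]
In particular $G_n$ converges locally a.s., and $R_j(n)/n\to\pi_j$ a.s.\
for a deterministic probability distribution $\{\pi_j\}_{j\ge1}$. This
distribution has mean $2$ and a finite moment of some order $p>1$.
\end{thm}

The last result determines which regular rules are scale-free.

\begin{thm}\label{powerlaw}
Let the rule be regular. If $m>1$, there is $c_*\in(0,\infty)$ such that
\[
\pi_j\ \sim\ c_*\,j^{-(1+\lambda/\kappa)}\qquad\mbox{as }j\to\infty.
\]
If $m\le1$, then $\sum_jj^p\pi_j<\infty$ for every $p$.

For a preferential non-condensing rule, regular or not, there is $c>0$ such
that $\sum_{j\ge k}\pi_j\ge ck^{-\lambda/a}$ for all $k\ge1$.
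\end{thm}

\begin{remark}\rm For $w=d+\beta$ we have $g\equiv1$, $\kappa=1$ and
$\lambda=2+\beta$, which gives the exponents of \cite{AGS} for single
edges. For the leaf rule the exponent is computed in Proposition
\ref{leaf}, and this proves the conjecture of \cite{HK}.
\end{remark}

\begin{remark}\rm The lower bound in (\ref{bounds}) excludes the random
friend tree, for which $\pi_1=1$ and the mean is not $2$. Graphs with
cycles are not treated here. For preferential rules which are not regular,
non-condensation is a hypothesis, and we obtain polynomial bounds on the
degree tail rather than an exponent.
\end{remark}

Section 2 contains the construction and the estimates which replace the
branching property. The three theorems are proved in Section 3.

\section{Continuous-time construction and estimates}

The letters $C,c,\eta$ denote positive constants which may change from
line to line. They may depend on the rule, and $C$ also on a moment order
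$p$, but never on the initial tree or on a distinguished vertex.

\subsection{Construction from clocks}
Name the $i$th child born to $y$ as $(y,i)$. Give each present or future
vertex $y$ an independent {\it clock}, that is, a Poisson process of unit
intensity on $(0,\infty)^2$. At a point $(t,\zeta)$ of its clock, $y$
receives a child if $y\in T_{t-}$ and $\zeta\le w(T_{t-},y)$. The sum of
the degrees in $D_t(v)$ increases by $2$ at a rate at most $b$ times its
value. By comparison with linear birth processes there is no explosion,
and for $p\ge1$,
\begin{equation}\label{yule}
\Big\|\sum_{x\in D_t(v)}d_t(x)\Big\|_p\le Cd(v)e^{2bt},\qquad
\|d_t(v)\|_p\le Cd(v)e^{bt}.
\end{equation}
If $T_0=G_0$ and $\tau_n$ is the $n$th birth time, then $\{T_{\tau_n}\}$
has the transition probabilities (\ref{model}). We therefore take
$G_n=T_{\tau_n}$.

Three standard facts will be used. First, if $t_x$ is the birth time of
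$x$, then for functions $F\ge0$,
\begin{equation}\label{births}
E\sum_{x\in D_t(v)\setminus\{v\}}F(t_x)\ \le\
b\int_0^tF(s)\,E\sum_{x\in D_s(v)}d_s(x)\,ds.
\end{equation}
By the strong Markov property, the chain restarts at time $t_x$ from a
tree in which $x$ is a leaf.

Second, by (\ref{bounds}), a leaf and its descendants form any prescribed
planted tree after any prescribed time in $[1/2,1]$, with a probability
bounded below in terms of that planted tree only.

Third, consider another chain with the same initial state and rates
$\tilde w$, where $w/\tilde w$ is bounded away from $0$ and $\infty$. By the
likelihood formula for point processes (\cite{Bremaud}, Chapter VI), the
relative entropy of the first chain with respect to the second, up to a
bounded stopping time $\sigma$, is
\begin{equation}\label{entropy}
E\int_0^\sigma\sum_y\Big(w\log\frac w{\tilde w}-w+\tilde w\Big)(T_s,y)\,ds
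\ \le\ E\int_0^\sigma\sum_y\frac{(w-\tilde w)^2}{\tilde w}(T_s,y)\,ds.
\end{equation}

\subsection{Estimates on the spread of influence}
Let $x_{-1},x_0,\dots,x_k$ be a path in $T$, and let $T'$ agree with $T$ at
$(x_0,x_{-1})$. Run chains from $T$ and $T'$, using the same clocks for the
vertices of the common branch and their descendants. Put
$B_j(t)=T_t(x_j,x_{j-1})$, and define $B'_j(t)$ likewise. These branches
decrease as $j$ increases. Let $J_t$ be the least $j\in\{0,\dots,k\}$ such
that $B_j(s)=B'_j(s)$ for all $s\le t$, with $J_t=k+1$ if there is none.

\begin{lem}\label{screen}
There is $c_0>0$ such that the following hold for $0\le j\le k$.

(i) For a local rule, $P(J_t>j)\le e^{Ct-c_0j}$.

(ii) For a regular or preferential rule, the total variation distance
between the laws of $B_j(t)$ and $B_j'(t)$ is at most $\chi(t)e^{-c_0j}$,
where $\chi(t)=C\exp(Ct^{1-\eps/2})$.
\end{lem}

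{\it Proof.} While $J=i\le k$, the two trees agree at $(x_i,x_{i-1})$. A
jump of $J$ to $i+l+1$ requires that a vertex of $B_i$ at distance at least
$l$ from $x_i$ receive a child in just one of the chains. By (\ref{local})
this has rate at most $Lq^l$. Fix $c>0$ with $e^c\sqrt q<1$. Then
$Ee^{cJ_t}\le e^{Ct}$, which gives (i).

Suppose the rule is regular, and let the chains also share the clock of
$x_{-1}$. Let $N_i(s)$ count the points of the clock of $x_i$ in
$(0,s]\times(0,a]$. In both chains $x_i$ has degree at least $1+N_i(s)$.
These points never cause a discrepancy, so we may condition on all of
them without changing the discrepancy rates. Apply (\ref{reg2}) at
$x_{i-1}$ in both trees. It shows that, while $J=i$, the total jump rate of
$J$ is at most $2L(1+N_{i-1}(s))^{-\eps}$. Taking the geometric mean with
the previous bound, the rate of a jump to $i+l+1$ is at most
\[
Cq^{l/2}(1+N_{i-1}(s))^{-\eps/2}.
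\]
The conditional probability that the first $n$ jumps have prescribed sizes
and occur by time $t$ is at most the integral of the product of these
bounds over $0<s_1<\dots<s_n<t$. The jumps start from distinct indices, and
the $N_i$ are independent, so the expectation of the product factorizes.
Also $E(1+N_i(s))^{-\eps/2}\le(as)^{-\eps/2}$ by Jensen's inequality. Hence
\[
Ee^{cJ_t}\le\sum_{n\ge0}\frac1{n!}\Big(C\sum_{l\ge0}e^{c(l+1)}q^{l/2}
\int_0^t(as)^{-\eps/2}ds\Big)^n\le\exp(Ct^{1-\eps/2}),
\]
and (ii) follows.

Suppose now the rule is preferential. By (i), we can fix $\delta>0$ such
that $P(J_s>j)\le e^{-cj/2}$ for $s=\delta j$. This suffices if $t\le s$.
Otherwise, modify each chain after time $s$ by computing the weights of
the vertices of $B_j$ as though $x_{j-1}$ were a leaf. In the modified
chains $B_j$ is autonomous. On $\{J_s\le j\}$, it therefore has the same
conditional law in both. By (\ref{pref}), (\ref{local}) and
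$\tilde w\ge a\,d$,
\[
\sum_y\frac{(w-\tilde w)^2}{\tilde w}\ \le\
\frac{L}{a}\,d(x_j)^{-\eps}\sum_y|w-\tilde w|\ \le\
\frac{L^2}{a}\,d(x_j)^{-\eps}.
\]
The process $1/d_r(x_j)$ has drift at most $-a/(2d_r(x_j))$, so
$Ed_r(x_j)^{-\eps}\le e^{-a\eps r/2}$. By (\ref{entropy}), the mean
conditional relative entropy of each modification is at most
$Ce^{-a\eps s/2}$. Pinsker's inequality now bounds the distance in (ii) by
$e^{-cj/2}+Ce^{-a\eps\delta j/4}$. \qed

\subsection{Second moment estimates}
In this subsection and the next, the rule is non-condensing, and is
regular or preferential. Fix $\rho<1$ with $\rho>\max(q,e^{-c_0/2})$. For a
complex function $f(T,v)$, invariant under isomorphisms, set
\[
\|f\|_d=\sup\frac{|f(T,v)|}{d(v)},\qquad
[f]=\sup\frac{|f(T,v)-f(T',v)|}{d(v)\rho^{\dist(v,u)}}.
\]
The second supremum is over $T,T'$ agreeing at some $(u,z)$, and
$v\in T(u,z)$. Let $\cal B$ be the Banach space with norm
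$\|f\|=\|f\|_d+[f]$. It contains $1$, the degree function $d$, the rule $w$,
and every bounded function of a ball of fixed radius. Define
\[
Z_t(f)=\sum_{x\in D_t(v)}f(T_t,x),\qquad Q_tf(T,v)=EZ_t(f).
\]
By the Markov property, $E[Z_{t+s}(f)|{\cal F}_t]=Z_t(Q_sf)$, where
$\{{\cal F}_t\}$ is the natural filtration. Thus $\{Q_t\}$ is a positive
semigroup. Its operator norm for $\|\cdot\|_d$ is $\|Q_td\|_d$, which has
exponential growth rate $\lambda$.

For $0\le r\le1$, with $0^0=1$, put
\[
A_t^r=\sum_{x\in D_t(v)}d_t(x)\,r^{\dist(x,v)},\qquad
\alpha_t(r)=\sup_{T,v}\frac{\|A^r_t\|_2}{d(v)}.
\]
The conditional Minkowski inequality gives
$\alpha_{t+s}(r)\le\alpha_t(r)\alpha_s(r)$. Hence
$\Lambda(r)=\lim_tt^{-1}\log\alpha_t(r)=\inf_tt^{-1}\log\alpha_t(r)$
exists. It is nondecreasing in $r$, with $\Lambda(0)=\lambda_0$ and
$\Lambda(1)\ge\lambda$.

\begin{prop}\label{second}
We have $\Lambda(r)<\Lambda(1)=\lambda$ for all $r<1$. Moreover, there is
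$\gamma<\lambda$ such that, for $f\in\cal B$, $t\ge0$ and $0\le s\le s_0$,
\begin{equation}\label{onestep}
\|Z_{t+s}(f)-Z_t(Q_sf)\|_2\ \le\ C(s_0)\,\|f\|\,d(v)\,e^{\gamma t}.
\end{equation}
\end{prop}

{\it Proof.} Since $\alpha_t(r)\le\alpha_t(0)+r\alpha_t(1)$ and
$\Lambda(0)<\Lambda(1)$, we have $\Lambda(r_0)<\Lambda(1)$ for some
$r_0>0$. H\"older's inequality gives
$\Lambda(r_0^\delta)\le\delta\Lambda(r_0)+(1-\delta)\Lambda(1)$ for
$0<\delta<1$. So $\Lambda(r)<\Lambda(1)$ for all $r<1$.

For $x\in T$, let $X_x=\sum_{y\in D_s(x)}f(T_s,y)$. We claim that, with
$r=\max(\rho^{1/4},e^{-c_0/16})$,
\begin{equation}\label{cov}
|{\rm Cov}(X_x,X_{x'})|\ \le\ C(s_0)\|f\|^2d(x)d(x')\,r^{\dist(x,x')}.
\end{equation}
By (\ref{yule}) we may assume $k=\dist(x,x')\ge4$. Let $uu'$ be a middle
edge of the path from $x$ to $x'$, with $u$ nearer to $x$. Let $\hat X_x$
be the analogue of $X_x$ for the chain started from $T(u,u')$ together with
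a leaf $u'$, in which $u'$ and its descendants have fresh clocks. Define
$\hat X_{x'}$ symmetrically. These two variables use disjoint sets of
clocks, so they are independent. Apply Lemma \ref{screen}(i) to the path
$u',u,\dots,x$ with $j=\lfloor k/4\rfloor$. On $\{J_s\le j\}$,
\[
|X_x-\hat X_x|\le[f]\,\rho^{k/4-1}\sum_{y\in D_s(x)}d_s(y).
\]
On the complement use the Cauchy--Schwarz inequality and (\ref{yule}) with
$p=4$. This gives $\|X_x-\hat X_x\|_2\le C(s_0)\|f\|d(x)r^k$. The same
holds for $x'$, and (\ref{cov}) follows.

Next, group the pairs in $D_t(v)$ by their last common ancestor $y$. The
pairs with a given $y$ contribute at most
$(\sum_xd_t(x)r^{\dist(x,y)})^2$ to the sum below, where $x$ runs over $y$
and its descendants. Restarting at the birth of $y$ and using
(\ref{births}), we get
\begin{align*}
E\sum_{x,x'\in D_t(v)}d_t(x)d_t(x')r^{\dist(x,x')}
&\le d(v)^2\alpha_t(r)^2+b\,d(v)\int_0^t\|Q_sd\|_d\,\alpha_{t-s}(r)^2ds\\
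&\le Cd(v)^2e^{2\gamma t},
\end{align*}
where $\gamma$ is fixed with $\max(\Lambda(r),\lambda/2)<\gamma<\Lambda(1)$.
Together with (\ref{cov}), applied conditionally on ${\cal F}_t$, this
proves (\ref{onestep}) for this $\gamma$.

Finally, (\ref{onestep}) with $f=d$ gives
$\alpha_{t+s}(1)\le\|Q_sd\|_d\,\alpha_t(1)+C(s)e^{\gamma t}$. Hence
$\Lambda(1)\le\max(s^{-1}\log\|Q_sd\|_d,\gamma)$ for every $s>0$. Since
$\gamma<\Lambda(1)$, letting $s\to\infty$ gives $\Lambda(1)=\lambda$. \qed

\subsection{Estimates on the mean semigroup}
We use the following fact from \cite{Nussbaum}, \cite{LS}. Let $Q$ be a
bounded operator on a complex Banach space. Suppose that, for all large
$n$, the restriction of $Q^n$ to some closed subspace of finite codimension
has norm at most $r^n$. Then the essential spectral radius of $Q$ is at
most $r$. Consequently the spectrum in $\{|z|>r\}$ consists of isolated
eigenvalues of finite algebraic multiplicity.

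\begin{prop}\label{gap}
There are $h\in\cal B$ with $\inf h>0$ and $Q_th=e^{\lambda t}h$, and a
bounded positive linear functional $\nu$ on $\cal B$ with
$\nu(1)=\nu(h)=1$ and $\nu(d)=2$, such that
\[
\|e^{-\lambda t}Q_tf-\nu(f)h\|\ \le\ Ce^{-\eta t}\|f\|
\qquad(f\in{\cal B},\ t\ge0).
\]
\end{prop}

{\it Proof. Step 1.} We first show that
\begin{equation}\label{LY}
[Q_tf]\ \le\ C\chi(t)\big(\alpha_t(\rho)[f]+\alpha_t(1)\|f\|_d\big).
\end{equation}
Take $T,T'$ and a path as in subsection 2.2, with $x_k=v$. For
$0\le j\le k$, let $T_t^{(j)}$ be $B_j(t)$ together with $x_{j-1}$ as a
leaf, and let $T_t^{(-1)}=T_t$. Put $Y_j=\sum_{x\in D_t(v)}f(T_t^{(j)},x)$.
Then
\[
Z_t(f)=Y_k+\sum_{j=0}^k(Y_{j-1}-Y_j),
\]
where $|Y_k|\le\|f\|_dA^1_t$ and
$|Y_{j-1}-Y_j|\le[f]\rho^{k-j}A^\rho_t$. The variable $Y_k$ is a function
of $B_k(t)$, and for $j\ge1$ the difference $Y_{j-1}-Y_j$ is a function of
$B_{j-1}(t)$. If two laws are at total variation distance $\delta$, the two
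means of a function differ by at most $\delta^{1/2}$ times the sum of its
two $L^2$ norms. By Lemma \ref{screen}(ii),
\[
\frac{|Q_tf(T,v)-Q_tf(T',v)|}{d(v)}\le C\chi(t)\Big([f]\alpha_t(\rho)
\sum_{j=0}^k\rho^{k-j}e^{-c_0j/2}+\|f\|_d\,\alpha_t(1)e^{-c_0k/2}\Big).
\]
As $\rho>e^{-c_0/2}$, this is (\ref{LY}). It follows that $Q_t$ is bounded
on $\cal B$, locally uniformly in $t$. Since $\chi(t)=e^{o(t)}$ and
$\Lambda(1)=\lambda$, the spectral radius of $Q_1$ is $e^\lambda$.

{\it Step 2.} We next bound the essential spectrum. For
$x\in D_t(v)\setminus\{v\}$, let $F_x$ be the branch of $T_t$ at $v$ which
contains $x$, together with $v$ as a leaf. By the definition of $[f]$,
\begin{equation}\label{fresh}
\Big|Q_tf(T,v)-E\sum_{x\in D_t(v)\setminus\{v\}}f(F_x,x)\Big|\ \le\
C\alpha_t(\rho)\|f\|\,d(v).
\end{equation}
Suppose $f$ vanishes on all trees with at most $N$ vertices. Such functions
form a closed subspace of finite codimension. The mean number of branches
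created at $v$ by time $t$ is at most $C(t)d(v)$. Conditionally on the past
at its birth, the degree sum of each has second moment at most $C(t)$. So
the expectation in (\ref{fresh}) is at most $C(t)\|f\|d(v)/N$ in modulus.
Choosing $N=N(t)$ large, we get $\|Q_tf\|_d\le C\alpha_t(\rho)\|f\|$. Two
applications of (\ref{LY}) then give, on this subspace,
\[
\|Q_{2t}f\|\ \le\ C\chi(t)^2\alpha_t(\rho)\alpha_t(1)\|f\|.
\]
The essential spectral radius of $Q_1$ is therefore at most
$e^{(\Lambda(\rho)+\lambda)/2}<e^\lambda$. Let $\cal E$ be the sum of the
generalized eigenspaces for the eigenvalues of modulus $e^\lambda$. It is
nonzero, finite-dimensional and closed under complex conjugation.

{\it Step 3.} We claim that, for $f\in\cal B$,
\begin{equation}\label{pos}
f\ge0\ \mbox{ and }\ \limsup_{n}e^{-\lambda n}\|Q_nf\|_d>0
\quad\Longrightarrow\quad\inf Q_1f>0.
\end{equation}
Indeed, there must be a tree $F$, a leaf $z$ of $F$ with neighbor $u$, and
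a vertex $x\ne z$ such that $f(F,x)>2\|f\|d(x)\rho^{\dist(x,u)}$. Otherwise
(\ref{fresh}) would give $\|Q_nf\|_d\le C\alpha_n(\rho)\|f\|$. It follows
that $f(\cdot,x)$ is bounded below by a positive constant on all trees
agreeing with $F$ at $(u,z)$. From any $(T,v)$, with probability bounded
below, $v$ has a child by time $1/2$ whose branch at time $1$ is a copy of
$F(u,z)$. This proves (\ref{pos}).

{\it Step 4.} Let $f\in\cal E$ be an eigenfunction with $\|f\|_d=1$. Then
$Q_nd\ge e^{\lambda n}|f|$, so $(z-Q_1)^{-1}d\ge|f|/(z-e^\lambda)$ for real
$z>e^\lambda$. Thus $(z-Q_1)^{-1}d$ has a pole at $e^\lambda$. Its leading
Laurent coefficient $h$ satisfies $h\ge0$, $h\ne0$ and $Q_1h=e^\lambda h$.
By (\ref{pos}), $\inf h>0$. Counting edges gives
\begin{equation}\label{edges}
Q_td=d-2+2Q_t1,
\end{equation}
and so $Q_nd\le d+CQ_nh\le Ce^{\lambda n}d$. This excludes Jordan blocks in
$\cal E$. Consequently $e^{-\lambda n}Q_n$ tends to the identity on
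$\cal E$ along some sequence $n_i\to\infty$.

Let $f_1,f_2\in\cal E$ with $f_1\ge0$ and $f_1\ne0$. By (\ref{pos}),
$\inf Q_1f_1>0$. By (\ref{edges}), with constants depending on $f_1,f_2$,
\[
|Q_nf_2|\ \le\ CQ_{n-1}d\ \le\ C(d+Q_nf_1).
\]
Multiplying by $e^{-\lambda n}$ and letting $n=n_i\to\infty$ yields
$|f_2|\le Cf_1$. Now let $f\in\cal E$ be real. Taking $f_1=h$ shows that
$s=\sup f/h$ is finite. If $sh-f$ were nonzero, we would get
$h\le C(sh-f)$, contradicting the definition of $s$. Hence $\cal E$ is
spanned by $h$.

The rest of the spectrum lies in a disk of radius less than $e^\lambda$.
This gives the stated estimate for integer $t$, where $f\mapsto\nu(f)h$ is
the spectral projection, and shows that $\nu$ is positive. Since $Q_t$
commutes with $Q_1$, $Q_th$ is a multiple of $h$. The multiple is positive,
multiplicative and locally bounded in $t$, so it equals $e^{\lambda t}$.
The estimate therefore extends to all $t$. By (\ref{edges}),
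$\nu(d)=2\nu(1)$, and $\nu(d)>0$ because $h\le Cd$. Rescale $h$ and $\nu$
so that $\nu(1)=1$. \qed

\begin{prop}\label{strong}
Let $T_0=G_0$. There is a random variable $W\in(0,\infty)$ such that
\begin{equation}\label{L2}
\Big\|e^{-\lambda t}\sum_{x\in T_t}f(T_t,x)-\nu(f)W\Big\|_2\ \le\
Ce^{-\eta t}\|f\|\qquad(f\in{\cal B}).
\end{equation}
If the sum changes by a bounded amount at each birth, then the difference
in (\ref{L2}) is $O(e^{-\eta t})$ a.s., for some $\eta>0$ independent of
$f$. In particular $ne^{-\lambda\tau_n}\to W$ a.s.
\end{prop}

{\it Proof.} Start from any $(T,v)$. For $\nu(f)=0$, write
$Z_t(f)-Q_tf(T,v)$ as the sum of the increments of $s\mapsto Z_s(Q_{t-s}f)$
over the intervals $[k,(k+1)\wedge t]$. Propositions \ref{second} and
\ref{gap} give
\[
\|Z_t(f)\|_2\le C\|f\|d(v)\sum_{0\le k\le t}e^{(\lambda-\eta)(t-k)}e^{\gamma k},
\]
which is exponentially smaller than $e^{\lambda t}$. By (\ref{onestep}),
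the martingale $e^{-\lambda t}Z_t(h)$ converges in $L^2$ at an exponential
rate. Its limit $W_v$ has $EW_v=h(T,v)$ and $\|W_v\|_2\le Cd(v)$. Writing
$f=\nu(f)h+(f-\nu(f)h)$ and summing over the initial vertices gives
(\ref{L2}), with $W=\sum_vW_v$.

If $v$ is a leaf, then $P(W_v>0)\ge(EW_v)^2/EW_v^2\ge c$. Every tree has a
leaf, so $P(W>0|{\cal F}_t)\ge c$ for all $t$. By L\'evy's zero--one law,
$W>0$ a.s.

Divide each interval $[k,k+1]$ into $\lceil e^{\eta k/2}\rceil$ equal
parts. By (\ref{L2}), Chebyshev's inequality and Borel--Cantelli, the
difference is a.s.\ $O(e^{-\eta t/2})$ at the division points. The case
$f=1$ shows that there are $O(e^{(\lambda-\eta/2)t})$ births between
consecutive points. This extends the bound to all $t$. \qed

\subsection{Estimates on a single degree}
Here the rule is only assumed regular. Fix $v\in T$, and abbreviate
$d_t=d_t(v)$ and $w_t=w(T_t,v)$. Let $\omega=\kappa$ if $m>1$. If $m\le1$,
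let $\omega>0$ be arbitrary, and allow constants to depend on it.

\begin{prop}\label{hub}
For all $p\ge2$, $\|d_t\|_p\le Cd_0e^{\omega t}$. If $m>1$, there is a
random variable $\xi\ge0$ such that $e^{-\kappa t}d_t\to\xi$ a.s.\ and
\begin{equation}\label{hubconv}
\|e^{-\kappa t}d_t-\xi\|_p+\|e^{-\kappa t}w_t-\kappa\xi\|_p\ \le\
Cd_0e^{-\eta t}.
\end{equation}
Moreover $E\xi\ge c$ when $v$ is a leaf, and $\xi>0$ a.s.\ when the rule
satisfies $w\ge a\,d$.
\end{prop}

{\it Proof.} For a bounded function $\phi$ of planted trees, let
$U_t(\phi)$ be the sum of $\phi$ over the branches of $T_t$ at $v$. Thus
$d_t=U_t(1)$. Constants below may depend on $\phi$. Define $V_t\phi$ by
\begin{equation}\label{V}
V_t\phi(S)=E_S\phi(S_t)+\int_0^tE_Sg(S_s)\,V_{t-s}\phi(\bullet)\,ds.
\end{equation}
For $S=\bullet$ this is a renewal equation, and its locally bounded
solution determines the other values. Write $\nabla_y$ for the increment on
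adding a leaf at $y$. The backward equation for $\{S_t\}$ gives
\begin{equation}\label{backward}
\partial_tV_t\phi(S)=\sum_{y\in S}w_\infty(S,y)\nabla_yV_t\phi(S)
+g(S)V_t\phi(\bullet).
\end{equation}

If $m\le1$, then $\int e^{-\omega s}E_\bullet g(S_s)ds<1$, and so
$|V_t\phi|\le Ce^{\omega t}$. If $m>1$, then
$e^{-\kappa s}E_\bullet g(S_s)$ is a probability density with an
exponential tail. Let $\mu$ be its mean. For such a density and an
exponentially decaying forcing term, the key renewal theorem holds with an
exponentially small error (\cite{Asmussen}, Section VII.2). Substituting
the result in (\ref{V}), we obtain, uniformly in $S$,
\begin{equation}\label{renewal}
V_t\phi(S)=c_\phi e^{\kappa t}H(S)+O(e^{(\kappa-\eta)t}),
\end{equation}
where
\[
H(S)=\int_0^\infty e^{-\kappa s}E_Sg(S_s)\,ds,\qquad
c_\phi=\frac1\mu\int_0^\infty e^{-\kappa s}E_\bullet\phi(S_s)\,ds.
\]
Note that $0\le H\le b/\kappa$, $H(\bullet)=1$ and $c_g=\kappa c_1>0$.
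Substitution in (\ref{V}) shows that $V_tH=e^{\kappa t}H$. In both cases,
then, $|V_t\phi|\le Ce^{\omega t}$.

Fix $t$ and consider $s\mapsto U_s(V_{t-s}\phi)$. By (\ref{backward}), its
drift is
\[
\big(w_s-U_s(g)\big)V_{t-s}\phi(\bullet)+
\sum_S\sum_{y\in S}\big(w(T_s,y)-w_\infty(S,y)\big)\nabla_yV_{t-s}\phi(S),
\]
where $S$ runs over the branches at $v$. By (\ref{reg1}) and (\ref{reg2}),
this is at most $Ce^{\omega(t-s)}d_s^{1-\eps}$ in modulus.

The martingale part over $[k,(k+1)\wedge t]$ is the sum of one martingale
for the births at $v$ and one for each branch. No two of these jump
together, so their quadratic variations add. The first has quadratic
variation at most $Ce^{2\omega(t-k)}d_{k+1}$. For a single branch $S$, both
$V_{t-s}\phi(S)$ and its drift are bounded by $Ce^{\omega(t-k)}$, by
(\ref{backward}) and (\ref{reg2}). Its martingale is therefore bounded by
$Ce^{\omega(t-k)}$. Apply the Burkholder--Davis--Gundy inequality from time
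$k$, or from the birth of the branch if that is later. Conditionally on
${\cal F}_k$, the quadratic variation for the $i$th branch then has
$L^{p/2}$ norm at most
\[
Ce^{2\omega(t-k)}P(d_{k+1}\ge i\,|\,{\cal F}_k)^{2/p}\ \le\
Ce^{2\omega(t-k)}\min(1,d_k^2/i^2).
\]
Sum over $i$ and apply the Burkholder--Davis--Gundy inequality again. The
whole martingale increment has conditional $L^p$ norm at most
$Ce^{\omega(t-k)}d_k^{1/2}$. As $\eps\le1/2$, we conclude that
\[
\|U_t(\phi)-U_0(V_t\phi)\|_p\ \le\
C\sum_{0\le k<t}e^{\omega(t-k)}\|d_k\|_p^{1-\eps}.
\]
Take $\phi=1$ and $y_n=\max_{k\le n}e^{-\omega k}\|d_k\|_p/d_0$. Then
$y_n\le C+Cy_n^{1-\eps}$, so $y_n\le C$. This proves the first assertion,
and also
\begin{equation}\label{linear}
\|U_t(\phi)-U_0(V_t\phi)\|_p\ \le\ Cd_0^{1-\eps}e^{\omega t}.
\end{equation}

Let $m>1$. Applying (\ref{linear}) from time $s\le t$ gives
\[
e^{-\kappa t}\|U_t(\phi)-U_s(V_{t-s}\phi)\|_p\le Cd_0e^{-\eps\kappa s}.
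\]
With $\phi=H$, this shows that $c_1e^{-\kappa s}U_s(H)$ converges in $L^p$
at an exponential rate. Call the limit $\xi$. Taking $s=t/2$ and
$\phi=1$ or $\phi=g$, and using (\ref{renewal}) and (\ref{reg1}), we get
(\ref{hubconv}). Almost sure convergence follows from Borel--Cantelli on
the grids $\delta\mathbb N$, $\delta>0$, and the monotonicity of $d_t$.

Letting $t\to\infty$ in (\ref{linear}) with $\phi=H$ gives
\begin{equation}\label{xi}
\|\xi-c_1U_0(H)\|_p\le Cd_0^{1-\eps}.
\end{equation}
Fix $N$ with $c_1N-C(N+1)^{1-\eps}\ge1$. If $v$ is a leaf, then with
probability bounded below it has at time $1$ exactly $N$ children, all of
them leaves. On this event $U_1(H)\ge N$, and (\ref{xi}) gives
$E[\xi|{\cal F}_1]\ge e^{-\kappa}$. So $E\xi\ge c$. If $w\ge a\,d$, then
$g\ge a$ and $H\ge a/\kappa$. In that case (\ref{xi}) gives
$P(\xi=0|{\cal F}_t)\le Cd_t^{-\eps}\to0$. \qed

\begin{cor}\label{noncond}
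Every regular rule is non-condensing, and $\kappa<\lambda$ when $m>1$.
\end{cor}

{\it Proof.} If $m\le1$, then $\lambda_0=0<\lambda$. If $m>1$, then
$\lambda_0\le\kappa$, and $Ed_t\ge ce^{\kappa t}$ whenever $v$ is a leaf.
For $s>\lambda$, let $\ell(s)\in(0,\infty)$ be the infimum of
$\int_0^\infty e^{-st}E|D_t(v)|dt$ over all trees $T$ and leaves $v$.
Restarting at the birth times $t_i$ of the children of $v$, we see that
each such integral is at least
\[
\ell(s)\,E\sum_ie^{-st_i}=\ell(s)\Big(s\int_0^\infty e^{-st}Ed_t\,dt-1\Big).
\]
Hence $s>\kappa$ and $cs/(s-\kappa)\le2$. Letting $s\downarrow\lambda$
gives $\lambda-\kappa\ge c\lambda/2$. \qed

The last estimate is needed to pass from the tail of $\{\pi_j\}$ to its
individual terms.

\begin{lem}\label{rate}
Let $m>1$. There is $\delta>0$ such that, for all $p\ge2$, $k\ge1$,
$t\ge0$ and leaves $v$,
\[
\|(w_t-\kappa d_t)\,I(d_t\le k)\|_p\ \le\ C(1+t)k^{1-\delta}.
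\]
\end{lem}

{\it Proof.} Write $I=I(d_t\le k)$. For $s+r\le t$, apply (\ref{linear})
from time $s$ on the event $\{d_s\le k\}$ to get
\begin{equation}\label{trunc}
\|(U_{s+r}(\phi)-U_s(V_r\phi))I\|_p\le Ce^{\kappa r}k^{1-\eps}.
\end{equation}
With $\phi=H$ and $r=t-s$, this gives
$\|U_s(H)I\|_p\le Cke^{-\kappa(t-s)}+Ck^{1-\eps}$. By (\ref{V}),
$0\le V_r1-1\le CH$ for $r\le1$. So (\ref{trunc}) with $\phi=1$ gives the
same bound for $\|(d_{s+r}-d_s)I\|_p$ when $r\le1$. Summing these
increments, we obtain for $0\le r\le t$,
\[
\|d_{t-r}I\|_p\le Cke^{-\kappa r}+C(1+t)k^{1-\eps}.
\]
Now take $\phi=g-\kappa$. Then $c_\phi=0$, so
$|V_r\phi|\le Ce^{(\kappa-\eta)r}$. By (\ref{trunc}) and (\ref{reg1}),
\[
\|(w_t-\kappa d_t)I\|_p\le Cke^{-\eta r}+C(1+t)e^{\kappa r}k^{1-\eps}.
\]
This also holds for $r>t$, since $\|d_t\|_p\le Ce^{\kappa t}$. Choose $r$
with $e^{\kappa r}=k^{\eps/2}$. \qed

\section{Proofs of the theorems}

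By Corollary \ref{noncond}, subsections 2.3 and 2.4 apply under the
hypotheses of each theorem. Unless stated otherwise, $T_0=G_0$. We record
that $E\sum_{x\in T_t}d_t(x)\le Ce^{\lambda t}$.

\subsection{Individual degrees and the largest degree}

{\bf Proof of Theorem \ref{Max}.} Let $m>1$. By Proposition \ref{hub},
applied at the birth of $v_i$, the limit
$\xi_i=\lim_te^{-\kappa t}d_t(v_i)$ exists a.s.\ and has the positivity
properties stated in (i). Since $ne^{-\lambda\tau_n}\to W\in(0,\infty)$,
part (i) holds with $\gamma_i=\xi_iW^{-\theta}$.

For (ii) we dominate the late vertices, as in \cite{AGS}. Put
$b_i=\sup_te^{-\kappa t}d_t(v_i)$, with degree $0$ before birth. For a
chain started with $v$ a leaf, (\ref{hubconv}) at integer times and
monotonicity give $\|\sup_te^{-\kappa t}d_t\|_p\le C$. By (\ref{births}),
for $p\kappa>\lambda$,
\[
E\sum_ib_i^p\ \le\ C+C\int_0^\infty e^{-p\kappa s}e^{\lambda s}ds\ <\ \infty.
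\]
Hence $b_i\to0$ a.s., and so
$e^{-\kappa t}\max_id_t(v_i)\to\max_i\xi_i<\infty$. For a leaf,
$P(\xi>0)\ge(E\xi)^2/E\xi^2\ge c$. Thus
$P(\max_i\xi_i>0|{\cal F}_t)\ge c$ for all $t$, and the maximum is a.s.\
positive. This proves (ii).

If $m\le1$, then $\|\sup_te^{-\omega t}d_t\|_p\le C$ for leaves and every
$\omega>0$. The same computation gives
$\sup_{i,t}e^{-\omega t}d_t(v_i)<\infty$ a.s. Therefore $M_n=n^{o(1)}$.

For (iii), since $b_i\to0$, it suffices to exclude ties among the positive
limits. Start the chain from any tree containing distinct vertices $u,v$,
and let $\xi_u,\xi_v$ be the upper limits of $e^{-\kappa t}d_t(u)$ and
$e^{-\kappa t}d_t(v)$. We must show that $P(\xi_u=\xi_v\in(0,\infty))=0$.

Let $z$ be the neighbor of $u$ on the path to $v$. Define rates $\tilde w$
as follows. In $T_t(u,z)$, compute the weights as though $z$ were a leaf.
In $T_t(z,u)$, use $w_\infty$. Under the resulting law $\tilde P$, these two
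branches are independent Markov chains. The first holding time $\sigma$ of
the branch containing $u$ is exponential, and $\xi_u$ is
$e^{-\kappa\sigma}$ times a variable independent of $\sigma$. So $\xi_u$
has no atom in $(0,\infty)$, and $\tilde P(\xi_u=\xi_v\in(0,\infty))=0$.

By (\ref{local}) and (\ref{reg2}), $\sum_y|w-\tilde w|\le2L$, and
$|w-\tilde w|\le2Ld_t(u)^{-\eps}$ at every $y\ne u$. Hence
\[
\sum_y\frac{(w-\tilde w)^2}{\tilde w}(T_t,y)\ \le\ C\,\Gamma_t,\qquad
\Gamma_t=\frac1{w(T_t,u)}+d_t(u)^{-\eps}.
\]
Let $\sigma_N$ be the time at which $\int_0^t\Gamma_sds$ reaches $N$. By
(\ref{entropy}), the relative entropy up to time $\sigma_N\wedge t$ is at
most $CN$ for all $t$. So $P\ll\tilde P$ on ${\cal F}_{\sigma_N}$. Taking
the union over $N$, we find that
\[
P\Big(\xi_u=\xi_v\in(0,\infty),\ \int_0^\infty\Gamma_t\,dt<\infty\Big)=0.
\]
By (\ref{hubconv}),
$\int_0^\infty|e^{-\kappa t}w(T_t,u)-\kappa\xi_u|\,dt<\infty$ $P$-a.s. On
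$\{\xi_u>0\}$ we therefore have $w(T_t,u)\ge\kappa\xi_ue^{\kappa t}/2$
outside a set of times of finite measure, on which $w\ge a$. Also $d_t(u)$
grows exponentially. Thus $\int_0^\infty\Gamma_tdt<\infty$ a.s.\ on
$\{\xi_u>0\}$, and (iii) follows. \qed

\subsection{Convergence of neighborhood and degree frequencies}

{\bf Proof of Theorem \ref{LLN}.} Let $f(T,x)$ be the indicator that the
ball of radius $r$ around $x$ is isomorphic to $F$, and put
$\pi^{(r)}(F)=\nu(f)$. A birth at $y$ can change $f(T,x)$ only if $x$ is
joined to $y$ by a path of length less than $r$ whose vertices have degree
at most $|F|$. So $\sum_xf(T_t,x)$ changes by a bounded amount at each
birth. Apply Proposition \ref{strong} to $f$ and to $1$ at time $\tau_n$,
and take the ratio. This gives the stated convergence and rate. In
particular $\pi_j=\nu(I(d=j))$.

Suppose $p>1$ and $\omega$ are such that $p\omega<\lambda$ and
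$\|d_t(v)\|_p\le Cd(v)e^{\omega t}$ for all $T,v$. Such a pair exists, with
$p\le2$, because $\lambda_0<\lambda$. By (\ref{births}),
\begin{equation}\label{moment}
E\sum_{x\in T_t}d_t(x)^p\le Ce^{p\omega t}+
C\int_0^te^{\lambda s}e^{p\omega(t-s)}ds\le Ce^{\lambda t}.
\end{equation}
Hence $\nu(f)\le C$ for every $f\in\cal B$ with $0\le f\le d^p$. It follows
that $\sum_jj^p\pi_j<\infty$ and $\nu(d\,I(d>k))\le Ck^{1-p}$. As
$\nu(1)=1$ and $\nu(d)=2$, we get $\sum_j\pi_j=1$ and $\sum_jj\pi_j=2$.

It remains to see that $\pi^{(r)}$ has total mass one. A set $A$ of
vertices of $G_n$ has at most $k|A|+\sum_{j>k}jR_j(n)$ neighbors, and
\[
\frac1n\sum_{j>k}jR_j(n)\ \to\ 2-\sum_{j\le k}j\pi_j\quad\mbox{a.s.}
\]
This limit tends to $0$ as $k\to\infty$. By induction on $r$, the upper
density of the vertices within distance $r$ of a vertex of degree greater
than $N$ tends to $0$ as $N\to\infty$. The balls around the other vertices
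have only finitely many shapes. \qed

\subsection{The tail of the limiting degree distribution}

{\bf Proof of Theorem \ref{powerlaw}.} If the rule is regular and $m\le1$,
then (\ref{moment}) holds for every $p$, by Proposition \ref{hub}. So all
moments are finite.

For the other statements we need a formula for $\pi_k$. Given $(T,v)$,
attach a new leaf $v'$ to $v$ and start the chain from the enlarged tree.
In the rest of this proof, $d_t$, $w_t$ and $\xi$ refer to $v'$, and their
probabilities and expectations are regarded as functions of $(T,v)$. Put
$f_{s,k}=w\,P(d_s\ge k)$. By (\ref{local}) and Lemma \ref{screen}(ii),
$f_{s,k}\in\cal B$. Classifying vertices by their age, the mean number of
vertices of degree at least $k$ at time $t$ is
\[
O(1)+\int_0^tE\sum_{x\in T_{t-s}}f_{s,k}(T_{t-s},x)\,ds.
\]
Multiply by $e^{-\lambda t}$ and let $t\to\infty$. Since
$0\le f_{s,k}\le b\,d$, (\ref{L2}) and dominated convergence give
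\begin{equation}\label{tail}
\sum_{j\ge k}\pi_j=\int_0^\infty e^{-\lambda s}\nu(f_{s,k})\,ds.
\end{equation}
For a preferential rule, $d_s$ dominates a Yule process of rate $a$, so
$f_{s,k}\ge a(1-e^{-as})^{k-1}$. Integrating over $s\ge a^{-1}\log k$
proves the last assertion of the theorem.

Now let the rule be regular with $m>1$. By positivity,
$|\nu(f)|\le\nu(d)\|f\|_d$. The Hahn--Banach theorem extends $\nu$, with the
same bound, to all real functions with $\|f\|_d<\infty$. The bound forces
the extension to be positive. Since $f_{s,k}$ is monotone in $s$, the
integral $\int e^{-\lambda s}f_{s,k}ds$ is a limit of Riemann sums in
$\|\cdot\|_d$. Taking differences in (\ref{tail}) therefore gives
\begin{equation}\label{pik}
\pi_k=\nu(w\psi_k),\qquad\psi_k=\int_0^\infty e^{-\lambda s}P(d_s=k)\,ds.
\end{equation}

Let $\sigma_k$ be the time at which $d_s$ reaches $k$. Substituting
$s=r+\kappa^{-1}\log k$, we have
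\[
k^{1/\theta}Ee^{-\lambda\sigma_k}=\lambda\int_{-\kappa^{-1}\log k}^\infty
e^{-\lambda r}P\big(e^{-\kappa s}d_s\ge e^{-\kappa r}\big)\,dr.
\]
By Proposition \ref{hub}, the integrand is at most
$e^{-\lambda r}\min(1,Ce^{p\kappa r})$, which is integrable on $\mathbb R$
when $p\kappa>\lambda$. Fix $\zeta>0$. By (\ref{hubconv}), as $k\to\infty$
the probability in the integrand lies between
$P(\xi\ge e^{-\kappa(r-\zeta)})-o(1)$ and
$P(\xi\ge e^{-\kappa(r+\zeta)})+o(1)$, uniformly in $(T,v)$ and in bounded
$r$. Also
\[
\lambda\int_{\mathbb R}e^{-\lambda r}P(\xi\ge e^{-\kappa(r\pm\zeta)})\,dr
=e^{\pm\lambda\zeta}E\xi^{1/\theta}.
\]
As $\zeta$ is arbitrary,
\begin{equation}\label{hit}
k^{1/\theta}Ee^{-\lambda\sigma_k}\to E\xi^{1/\theta}\quad
\mbox{uniformly in }(T,v).
\end{equation}

The jump from $k$ to $k+1$ occurs at rate $w_t$, so
\[
Ee^{-\lambda\sigma_{k+1}}=E\int_0^\infty e^{-\lambda t}w_t\,I(d_t=k)\,dt.
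\]
By Lemma \ref{rate}, the event $\{d_t=k,\ |w_t-\kappa k|>k^{1-\delta/2}\}$
has probability at most $C(1+t)^pk^{-p\delta/2}$. Hence, for every $p\ge2$,
\[
|Ee^{-\lambda\sigma_{k+1}}-\kappa k\psi_k|\ \le\
k^{1-\delta/2}\psi_k+Ck^{1-p\delta/2}.
\]
Taking $p$ large and using (\ref{hit}), we get
$k^{1+1/\theta}\psi_k\to\kappa^{-1}E\xi^{1/\theta}$ uniformly in $(T,v)$.
By (\ref{pik}),
\[
k^{1+1/\theta}\pi_k\ \to\ c_*=\kappa^{-1}\nu\big(w\,E\xi^{1/\theta}\big).
\]
Proposition \ref{hub} gives $c\le E\xi^{1/\theta}\le C$, and
$a\le\nu(w)\le2b$. So $0<c_*<\infty$. \qed

\subsection{Examples}

\begin{prop}
The rules (a), (b) and (c) of subsection 1.1 have the properties stated
there.
\end{prop}

{\it Proof.} (a) If $T,T'$ agree at $(u,z)$, the only weight in $T(u,z)$
which can differ is that of $u$, by at most $\sup K$. So the rule is local.
For a planted tree $S$ with root $u$, take $g(S)=K(\infty,d(u))$, and define
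$w_\infty$ by giving the missing neighbor of $u$ infinite degree. Then
(\ref{reg1}) and (\ref{reg2}) follow from the assumed convergence of $K$.

(b) Let $r$ bound the number of steps. To visit all of a subtree $F$
containing its starting point $x$, the algorithm must traverse each edge
of $F$ away from $x$. A union bound over the steps at which this happens
gives
\[
d(x)\,P_x(\mbox{all of $F$ is visited})\le C\prod_{p\in F}d(p)^{1-d_F(p)},
\]
where $d_F$ is the degree within $F$. The probability vanishes if $F$ has
more than $r$ edges. Fix a path $\Pi$, and let $F$ be spanned by $\Pi$ and
$x$. Passing from $\Pi$ to $F$ multiplies the product by the probability
that simple random walk, started at the vertex of $\Pi$ nearest to $x$,
goes straight to $x$. These probabilities sum to at most $(r+1)^2$ over the
relevant $x$. Hence
\[
\sum_xd(x)\,P_x(\mbox{all of $\Pi$ is visited})\le
C\prod_{p\in\Pi}d(p)^{1-d_\Pi(p)}.
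\]
With $\Pi=\{v\}$, this gives $w(T,v)\le(a+C)d(v)$.

If $T,T'$ agree at $(u,z)$, explorations which do not visit $z$ contribute
equally to $w(T,y)$ and $w(T',y)$, for $y\in T(u,z)$. Take for $\Pi$ the path
from $y$ to $z$. Then $|w(T,y)-w(T',y)|$ is at most $C$ times the
probability that simple random walk from $u$ goes straight to $y$, and it
vanishes if $\dist(y,u)\ge r$. This implies (\ref{local}) and (\ref{pref}).
Finally $\lambda_0\le a+C$ by (\ref{yule}), while $\lambda\ge2a$. The rule
is thus non-condensing when $a>C$.

(c) The measure $d(\cdot)$ is stationary for the walk, so
$w\le(a+1)d$. Suppose $T,T'$ agree at $(u,z)$ and $y\in T(u,z)$. By
reversibility, in either tree the walks which visit $z$ contribute to the
weight of $y$ at most
\[
d(y)\,P_y(\mbox{one of the first $N$ steps goes from $u$ to $z$}).
\]
This is at most $d(y)EN/d(u)$, which gives (\ref{pref}). By stationarity,
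its sum over the $y$ with $\dist(y,u)\ge k$ is at most $E[N;N>k]$, which
gives (\ref{local}). The total weight of $T$ is $(2a+1)|T|-2a$. Therefore
$\lambda\ge2a+1>a+1\ge\lambda_0$. \qed

We end with a case in which the exponent has a closed form. It is the
exponent conjectured for the degree distribution in \cite{HK}.

\begin{prop}\label{leaf}
Let $w(T,v)$ be $\beta>0$ plus the number of leaves adjacent to $v$. If
$\beta\ge1$, all moments of $\{\pi_j\}$ are finite. If $\beta<1$, then
\[
\pi_j\sim c_*j^{-(1+1/\theta)},\qquad
\theta=\frac{2(1-\beta)}{1+\sqrt{1+4\beta^2}},
\]
and $M_n/n^\theta$ has a finite positive limit a.s.
\end{prop}

{\it Proof.} Here $g(S)=I(S=\bullet)$, and $\{S_t\}$ leaves $\bullet$ at
rate $\beta$. So $E_\bullet g(S_t)=e^{-\beta t}$ and $m=1/\beta$, and
$\kappa=1-\beta$ when $\beta<1$. Start $\{T_t\}$ from a tree with at least
three vertices, so that every leaf has weight $\beta$. The mean numbers
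$n(t)$ of vertices and $l(t)$ of leaves satisfy
\[
n'=\beta n+l,\qquad l'=\beta n+(1-\beta)l.
\]
By Proposition \ref{gap}, $n(t)$ grows at exponential rate $\lambda$. So
$\lambda$ is the larger eigenvalue $(1+\sqrt{1+4\beta^2})/2$ of this
system. Now apply Theorems \ref{Max} and \ref{powerlaw}. \qed

\end{document}
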